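\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,graphicx}
\usepackage[centering]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{que}[thm]{Question}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
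\DeclareMathOperator{\im}{Im}
\def\so{\raisebox{.5ex}{\scalebox{0.6}{\#}}\kern-.02emo}

\title[Sharp counting and large transcendence degree]{Sharp counting over finitely generated fields and large transcendence degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sharp o-minimality leads to polylogarithmic bounds for the number of algebraic points on a transcendental set. We prove a bound of this kind over fields of positive transcendence degree. If a holomorphic curve is definable in a sharply o-minimal structure and lies on no algebraic variety of dimension $k+1$, then it has polynomially many points of size $T$ over any finitely generated field of transcendence degree $k$. This is the case of one curve and one field in a conjecture of Binyamini, Hirata-Kohno, Kawashima and Salant, in the whole conjectured range of $k$.

The same method removes the ``technical hypothesis'' from the theory of large transcendence degree for the exponential function. Let $x_1,\dots,x_d$ and $y_1,\dots,y_\ell$ be any two $\Q$-linearly independent tuples of complex numbers, with $d\ell>d+\ell$. We show that at least $\lfloor d\ell/(d+\ell)\rfloor$ of the numbers $e^{x_iy_j}$ are algebraically independent. Diaz proved this under a Diophantine condition on both tuples. Without such a condition, it was not known that the transcendence degree tends to infinity with $d$ and $\ell$.
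\end{abstract}
\maketitle

\section{Introduction}

\subsection{Notation}
We write $\Delta(a,r)\subset\C$ for the closed disc of center $a$ and radius $r$, and put $\Delta(r):=\Delta(0,r)$. A function is holomorphic on a closed disc if it is holomorphic near that disc, and $M(f,r)$ is the maximum of $|f|$ on $\Delta(r)$. Zeros are counted with multiplicity. When speaking of definable sets we identify $\C$ with $\R^2$.

As in \cite{BNZ}, $\poly_\cF(D,T)$ stands for a polynomial with positive coefficients that depends only on $\cF$ and on the ambient filtered structure. The letters $c,C$ denote positive constants that may change from line to line. These, and the constants implicit in $O(\cdot)$, may depend on the field $K$ of Section~\ref{sec:counting} and on its generators, unless they are called absolute.

\subsection{About this paper}
Sharply o-minimal (\so-minimal) structures were introduced by Binyamini and Novikov \cite{ICM}, and their foundations were developed by Binyamini, Novikov and Zak \cite{BNZ}. Their purpose is arithmetic: polynomial bounds on the complexity of definable sets should give polynomial bounds on the number of special points. Over number fields this led to the proof of Wilkie's conjecture \cite{Wilkie}; see \cite{Carmon,BCN} for later developments.

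The next step is to pass from transcendence to algebraic independence. Let $X\subset\R^n$ be definable in a \so-minimal structure with sharp derivatives, and let $k<n-\dim X$. Discard the points at which $X$ meets some $(k+1)$-dimensional variety in positive dimension. Binyamini, Hirata-Kohno, Kawashima and Salant \cite[Conjecture 1]{BHKS} conjecture that only polynomially many (in $T$) of the remaining points lie on $k$-dimensional varieties over $\overline\Q$ of degree and logarithmic height at most $T$. For suitable trajectories of polynomial vector fields and $k<\sqrt n-1$, they prove that these points can be covered by polynomially many exponentially small balls. They also observe \cite[\S2.3]{BHKS} that their conjecture, applied to points with coordinates in a single finitely generated field, would answer the following classical question.

\begin{que}\label{que}
Let $x_1,\dots,x_d$ be linearly independent over $\Q$, and likewise $y_1,\dots,y_\ell$. Must the transcendence degree of the field generated by the numbers $e^{x_iy_j}$ tend to infinity with $\min(d,\ell)$?
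\end{que}

A covering by small balls does not suffice for this, since one ball may hold many points. The underlying difficulty is that a finitely generated field has no Liouville inequality: a nonzero element of small size can be arbitrarily close to $0$. The axioms of \so-minimality do not seem to help, since they bound numbers of zeros and give no lower bounds on absolute values.

We show that bounds on numbers of zeros are nevertheless enough. For holomorphic curves, we prove the conjectured bound for points over a single field (Theorem~\ref{thm:count}). We then answer Question~\ref{que} affirmatively, with the same bounds that were known under Diophantine assumptions (Theorem~\ref{thm:exp}).

\subsection{Sharply o-minimal structures}
An FD-filtration $\Omega=\{\Omega_{\cF,D}\}$ on an o-minimal expansion $\cS$ of the real field sorts the definable sets by a \emph{format} $\cF$ and a \emph{degree} $D$. We use only the weakest of the three axiom systems of \cite{BNZ}, that of a \emph{presharp} structure \cite[Definition 1.6]{BNZ}. It requires the following.
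\begin{itemize}
\item The format of a set is at least its ambient dimension, and a real hypersurface of degree $D$ in $\R^n$ lies in $\Omega_{n,D}$.
\item Complements, projections, products with $\R$, and binary unions and intersections raise the format by at most one, while degrees add.
\item A subset of $\R$ in $\Omega_{\cF,D}$ has at most $\poly_\cF(D)$ connected components.
\end{itemize}
Every \so-minimal structure is presharp. By \cite[Proposition 1.14]{BNZ}, the bound on connected components holds in every dimension. Intersecting a graph with two real hypersurfaces, we obtain the only consequence of sharpness that we need.

\begin{fact}\label{fact}
Let $(\cS,\Omega)$ be presharp and let $\gamma:\Delta(2)\to\C^n$ be holomorphic with graph in $\Omega_{\cF,D}$. For every polynomial $P\in\C[X_1,\dots,X_n]$ of degree at most $b$, the zero set of $\re P\circ\gamma$ on any circle in $\Delta(2)$ has at most $\poly_\cF(D,b)$ connected components.
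\end{fact}

\subsection{Points over finitely generated fields}\label{sec:counting}
Let $K\subset\C$ be a finitely generated field of transcendence degree $k$, and fix a tuple $u$ of generators.

\begin{defi}[Size]
For real $N\ge0$, let $\cA_N\subset K$ be the set of values $P(u)$, where $P$ is a polynomial over $\Z$ of degree at most $N$ whose coefficients have absolute values summing to at most $e^N$. A vector in $K^n$ has \emph{size at most $N$} if it can be written as $(a_1/a_0,\dots,a_n/a_0)$ with all $a_i\in\cA_N$. For $\Gamma\subset\C^n$, we denote by $\Gamma(K,T)$ the set of points of $\Gamma\cap K^n$ of size at most $T$.
\end{defi}

For $K=\Q$ the size is the logarithmic height.

\begin{thm}\label{thm:count}
Let $(\cS,\Omega)$ be presharp, let $\gamma:\Delta(2)\to\C^n$ be holomorphic with graph in $\Omega_{\cF,D}$, and put $\Gamma:=\gamma(\Delta(1))$. Suppose that $\Gamma$ lies on no complex algebraic variety of dimension at most $k+1$. Then
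\[
\#\Gamma(K,T)\le C\cdot\poly_\cF(D,T)\qquad\text{for all }T\ge1,
\]
where $C$ depends only on $K$, $u$, $\cF$ and the filtered structure.
\end{thm}

\begin{rem}
The exponent of $T$ does not depend on $K$, which is what transcendence applications require. The hypothesis on $\Gamma$ is that of \cite[Conjecture 1]{BHKS}, and it allows every $k\le n-2$. Neither sharp derivatives nor sharp cellular decomposition is assumed. We do not prove the full conjecture, in which the field may vary from point to point and $X$ may have any dimension.
\end{rem}

\subsection{Large transcendence degree}
For exponential curves the method can be run with no loss in the exponents.

\begin{thm}\label{thm:exp}
Let $x_1,\dots,x_d\in\C$ be linearly independent over $\Q$, and let $y_1,\dots,y_\ell\in\C$ be linearly independent over $\Q$, where $d,\ell\ge1$. With $i,j$ running over all indices, the following hold.
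\begin{enumerate}
\item If $d\ell>d+\ell$, then $\displaystyle\trdeg\Q(e^{x_iy_j})\ge\Big\lfloor\frac{d\ell}{d+\ell}\Big\rfloor$.
\item If $d\ge2$, then $\displaystyle\trdeg\Q(x_i,e^{x_iy_j})\ge\Big\lfloor\frac{d\ell+d}{d+\ell}\Big\rfloor$.
\item $\displaystyle\trdeg\Q(x_i,y_j,e^{x_iy_j})\ge\frac{d\ell}{d+\ell}$.
\end{enumerate}
\end{thm}

For example, if $\beta$ is any transcendental number and $m\ge2$, then at least $m$ of the numbers $e,e^\beta,\dots,e^{\beta^{4m-2}}$ are algebraically independent.

The cases in which the lower bound is $1$ are the theorems of Hermite--Lindemann and Gelfond--Schneider and the six exponentials theorem. Transcendence degree $2$ was first reached by Gelfond, and Tijdeman \cite{Tij2} freed such results from Diophantine assumptions. Large transcendence degree was reached by Chudnovsky and then by Philippon \cite{Phi} and Nesterenko, and Diaz \cite{Diaz} obtained the bounds of Theorem~\ref{thm:exp}. These results assume a \emph{technical hypothesis} on both tuples. In its usual form it asks that, for every $\eps>0$ and all large $H$,
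\[
|h_1x_1+\dots+h_dx_d|\ge\exp(-H^\eps)\qquad\text{for all }h\in\Z^d\text{ with }0<\max|h_i|\le H,
\]
and the same for the $y_j$. See \cite[Chapter 14]{NP} for a survey, and \cite[\S2.3]{BHKS}, where Question~\ref{que} is recorded as open. The content of Theorem~\ref{thm:exp} is that no such hypothesis is needed.

\subsection{The method}
Although we cannot bound the absolute values in $\cA_N$ from below, we can bound their \emph{number}: they have only $O(N^{k+1})$ different orders of magnitude. This is an archimedean form of the familiar fact that elements with distinct valuations are linearly independent. It gives a criterion for algebraic independence (Proposition~\ref{prop:crit}) that asks for elements of small size whose logarithmic absolute values grow \emph{at least} geometrically. Jumps of any size are allowed. This differs from the two-sided criteria of Chudnovsky, Nesterenko and Philippon (see \cite{Phi,NP}), which need regular growth.

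We produce such elements as ratios of two values of one auxiliary function. Their magnitudes are trapped between two values of the Chebyshev function $\Phi$ of the set of interpolation points. If the points cluster, as they do when the technical hypothesis fails, then $\Phi$ may be huge and irregular. But $\Phi$ is always superadditive, and this is exactly what the criterion needs.

The remaining tools are classical: Siegel's lemma, bases of maximal determinant, Fekete points, and the Frobenius factorization of a differential operator. For constant coefficients, Lemma~\ref{lem:growth} is a form of Tijdeman's growth estimate \cite{Tij1}. The passage from zero bounds to growth bounds in Lemma~\ref{lem:poly} is in the spirit of \cite{RY}. No elimination theory is used.

\subsection{Structure of this paper}
In Section~\ref{sec:mag} we prove the criterion. In Section~\ref{sec:clusters} we construct the elements to which it is applied. In Section~\ref{sec:wronsk} we show that this construction is available on curves in presharp structures. Theorems~\ref{thm:count} and~\ref{thm:exp} are proved in Section~\ref{sec:main}; the second does not depend on Section~\ref{sec:wronsk}. As an application of Theorem~\ref{thm:count}, in Section~\ref{sec:ell} we answer the analogue of Question~\ref{que} for elliptic functions.

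\section{Magnitudes in finitely generated fields}\label{sec:mag}

Fix $K,u,k$ as in Section~\ref{sec:counting}. Note that $\cA_N\cdot\cA_{N'}\subset\cA_{N+N'}$, and that a sum of at most $m$ elements of $\cA_N$ lies in $\cA_{N+\log m}$.

\begin{lem}\label{lem:card}
For $N\ge1$ we have $cN^{k+1}\le\log\#\cA_N\le CN^{k+1}$.
\end{lem}
\begin{proof}
Choose a transcendence basis $\theta$ among the generators. For large $N$, the polynomials in $\theta$ of degree at most $N$ with integer coefficients in $[0,e^{N/2}]$ are distinct elements of $\cA_N$. This gives the lower bound.

Choose a basis of $K$ over $\Q(\theta)$ containing $1$, and a nonzero $q\in\Z[\theta]$ such that multiplication by each $qu_i$ has a matrix over $\Z[\theta]$. For $a\in\cA_N$, the coordinates of $q^{\lfloor N\rfloor}a$ are then polynomials in $\Z[\theta]$ of degree $O(N)$ with coefficients bounded by $e^{O(N)}$. This gives the upper bound.
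\end{proof}

Put $\cL_N:=\{\log|a|:a\in\cA_N,\ a\ne0\}$.

\begin{lem}\label{lem:mag}
For $N\ge1$, the set $\cL_N$ is covered by $O(N^{k+1})$ intervals of length $1$.
\end{lem}
\begin{proof}
Suppose that $\cL_N$ meets at least $2m$ of the intervals $[i,i+1)$, $i\in\Z$. Using every other one, we find nonzero $a_1,\dots,a_m\in\cA_N$ with $|a_{i+1}|\ge2|a_i|$. Their $2^m$ subset sums are distinct and lie in $\cA_{N+\log m}$. By Lemma~\ref{lem:card} we get $m\le C(N+\log m)^{k+1}$, so $m=O(N^{k+1})$.
\end{proof}

\subsection{A criterion for algebraic independence}

\begin{defi}[Ladders]
Let $B\ge1$. A sequence $\xi_0,\dots,\xi_I\in K^*$ is a \emph{$B$-ladder} if the numbers $\lambda_i:=\log|\xi_i|$ are positive and
\[
\lambda_j\ge6^{j-i}\lambda_i/B\qquad\text{for all }i\le j.
\]
\end{defi}

\begin{prop}\label{prop:crit}
Let $\xi_0,\dots,\xi_I$ be a $B$-ladder, where $\xi_i$ has size at most $N_i\ge1$. There is a constant $C_B$, depending only on $K,u,B$, such that
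\begin{equation}\label{eq:crit1}
6^I\lambda_0\le C_B\Big(\lambda_0+\sum_iN_i\Big)^{k+1}.
\end{equation}
More generally, for every $0\le I_1\le I$ and $\kappa\ge1$,
\begin{equation}\label{eq:crit2}
6^{I-I_1}\min\big(\lambda_{I_1},\ \kappa6^{I_1}\lambda_0\big)\le C_B\Big(\lambda_0+\kappa\sum_{i<I_1}N_i+\sum_{i\ge I_1}N_i\Big)^{k+1}.
\end{equation}
\end{prop}
\begin{proof}
It suffices to prove \eqref{eq:crit2}. Put $m_i:=\lceil6B^2\kappa\rceil$ for $i<I_1$ and $m_i:=\lceil6B^2\rceil$ for $i\ge I_1$. Put $N:=\lambda_0+\sum m_iN_i$, and consider
\[
\Sigma:=[0,\lambda_0]+\sum_{i<I}\{0,\lambda_i,\dots,m_i\lambda_i\}\subset\R.
\]
We estimate the Lebesgue measure $|\Sigma|$ in two ways.

Write $\xi_i=a_i/b_i$ with $a_i,b_i\in\cA_{N_i}$. For integers $0\le s\le\lambda_0/\log2$ and $0\le s_i\le m_i$, the product $2^s\prod_{i<I}a_i^{s_i}b_i^{m_i-s_i}$ lies in $\cA_N$. Hence a translate of $\Sigma$ lies in $\cL_N+[0,1]$, and Lemma~\ref{lem:mag} gives $|\Sigma|=O(N^{k+1})$.

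Next put $r_i:=\min(m_i,\lambda_{i+1}/\lambda_i)$. We claim that $|\Sigma|\ge\lambda_0\prod_{i<I}r_i$. Start with $\Sigma_0:=[0,\lambda_0)$, and suppose that $\Sigma_i$ is contained in an interval $[s,s+\lambda_i)$. The periodic set $\Sigma_i+\lambda_i\Z$ has density $|\Sigma_i|/\lambda_i$. By averaging over $s'\in[s,s+\lambda_i)$, some window $[s',s'+r_i\lambda_i)$ meets it in a set $\Sigma_{i+1}$ of measure at least $r_i|\Sigma_i|$. This window has length at most $\lambda_{i+1}$ and lies in $[s,s+(m_i+1)\lambda_i)$. Therefore $\Sigma_{i+1}\subset\Sigma_i+\{0,\lambda_i,\dots,m_i\lambda_i\}$, and the construction can be continued. Since $\Sigma_I\subset\Sigma$, the claim follows.

It remains to bound the product. Call $i$ a \emph{jump} if $\lambda_{i+1}/\lambda_i>m_i$. Over a run of $s\ge0$ consecutive indices with no jump, the product of the $r_i$ telescopes and is at least $6^s/B$. If there is no jump below $I_1$, then $\lambda_0\prod_{i<I_1}r_i=\lambda_{I_1}$. If there are $q\ge1$ such jumps, they leave $q+1$ runs, and each jump contributes at least $6B^2\kappa$. So in this case
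\[
\prod_{i<I_1}r_i\ge6^{I_1}\kappa^qB^{2q-(q+1)}\ge\kappa6^{I_1}.
\]
The same argument gives $\prod_{I_1\le i<I}r_i\ge6^{I-I_1}/B$.
\end{proof}

\subsection{Comparing two norms}
We need a form of Siegel's lemma in which there are only slightly more unknowns than equations.

\begin{lem}\label{lem:siegel}
Let $N\ge\max(1,\log\mu)$. Consider at most $4\mu/5$ homogeneous linear equations in $\mu$ unknowns, each with a coefficient vector in $K^\mu$ of size at most $N$. They have a nonzero common solution with coordinates in $\cA_{O(N)}$.
\end{lem}
\begin{proof}
Clearing denominators, we may assume that the coefficients lie in $\cA_N$. Put $e_s:=\log\#\cA_{2sN}$. By Lemma~\ref{lem:card} we have $e_s\le Cs^{k+1}e_1$, so $e_{s+1}<\frac54e_s$ for some $1\le s\le C$. Each linear form maps $(\cA_{2sN})^\mu$ into $\cA_{2(s+1)N}$. Hence two distinct vectors give the same values to all the forms, and their difference is a solution.
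\end{proof}

For a finite set $U$ of linear functionals we write $|f|_U:=\max_{\phi\in U}|\phi(f)|$. The point of the next proposition is that the subspace in (a) need not be defined over $K$.

\begin{prop}\label{prop:norms}
Let $E$ be a complex vector space with a basis $f_1,\dots,f_\mu$, and let $N\ge\max(1,\log\mu)$. Let $U,V\subset E^*$ be finite sets such that $(\phi(f_i))_i$ lies in $K^\mu$ and has size at most $N$ for each $\phi\in U\cup V$. Suppose that $|\cdot|_V$ is a norm, and that for some $a,b\in\R$:
\begin{enumerate}
\item[(a)] $|f|_U\le e^{-a}|f|_V$ on a subspace $E'$ of codimension at most $4\mu/5$;
\item[(b)] $|f|_U\ge e^{-b}|f|_V$ on all of $E$.
\end{enumerate}
Then there is $\xi\in K^*$ of size $O(N)$ with $a-\log(2\mu^2)\le\log|\xi|\le b$.
\end{prop}
\begin{proof}
Put $w:=e^a/(2\mu)$. From the list consisting of the functionals $w\phi$, $\phi\in U$, and those of $V$, choose a basis of $E^*$ whose determinant has maximal modulus. Say it consists of $wU_0$ and $V_0$. By Cramer's rule, every member of the list is a combination of this basis with coefficients of modulus at most $1$. Thus
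\begin{equation}\label{eq:cramer}
\max(w|f|_U,|f|_V)\le\mu\max(w|f|_{U_0},|f|_{V_0})\qquad\text{for all }f\in E.
\end{equation}
If $\#U_0>4\mu/5$, then $\#V_0<\dim E'$, and some nonzero $f\in E'$ is killed by $V_0$. Then \eqref{eq:cramer} and (a) give $|f|_V\le\mu w|f|_U\le|f|_V/2$, which is absurd. So $\#U_0\le4\mu/5$.

By Lemma~\ref{lem:siegel}, there is a nonzero $f$ killed by $U_0$ with coordinates in $\cA_{O(N)}$. By \eqref{eq:cramer} it satisfies $|f|_U\le2\mu^2e^{-a}|f|_V$. Take $\xi:=\psi(f)/\phi(f)$, where $\psi\in V$ and $\phi\in U$ attain the two maxima. The upper bound is (b).
\end{proof}

\section{Moderate spaces and clusters}\label{sec:clusters}

In this section the constants $C$ are absolute. The field $K$ affects only the implicit constants in the bounds on sizes.

\subsection{Moderate spaces}

\begin{lem}\label{lem:factor}
Let $f\not\equiv0$ be holomorphic on $\Delta(\varrho)$, where $\varrho\ge20$, and suppose that $M(f,\varrho)\le e^\beta M(f,1)$. Write $f=pg$, where $p$ is the monic polynomial whose zeros are the zeros of $f$ in $\Delta(4)$. Then
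\[
\deg p\le\frac{\beta}{\log((\varrho-4)/5)}\le\beta,\qquad\text{and}\qquad\Big|\log\frac{|g|}{M(f,3)}\Big|\le C\beta\quad\text{on }\Delta(3).
\]
\end{lem}
\begin{proof}
Let $\nu:=\deg p$. We have $|p|\le5^\nu$ on $\Delta(1)$ and $|p|\ge(\varrho-4)^\nu$ on $|z|=\varrho$. Hence
\[
M(g,1)\le M(g,\varrho)\le\Big(\frac5{\varrho-4}\Big)^\nu e^\beta M(g,1),
\]
which bounds $\nu$. The function $\log M(g,\varrho)-\log|g|$ is nonnegative and harmonic on $\Delta(4)$, and is at most $\beta$ at some point of $\Delta(1)$. By Harnack's inequality it is at most $C\beta$ on $\Delta(3)$. Finally, $7^{-\nu}M(f,3)\le M(g,\varrho)\le e^\beta M(f,3)$.
\end{proof}

Fix once and for all a number $R\ge20$ with $\log(e^2R)\le\frac65\log((R-4)/5)$.

\begin{defi}[Moderate spaces]
A $\mu$-dimensional space of holomorphic functions on $\Delta(R)$ is \emph{moderate} if it is annihilated by an operator $(\partial-h_\mu)\cdots(\partial-h_1)$, where the $h_i$ are holomorphic on $\Delta(R)$ and $|h_i|\le\mu/(R+1)$ there.
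\end{defi}

\begin{lem}\label{lem:growth}
A nonzero element $f$ of a moderate space of dimension $\mu$ satisfies $M(f,R)\le(e^2R)^\mu M(f,1)$, and has at most $6\mu/5$ zeros in $\Delta(4)$.
\end{lem}
\begin{proof}
Put $H:=\mu/(R+1)$, $f_0:=f$ and $f_n:=(\partial-h_n)f_{n-1}$, so that $f_\mu=0$. Applying Cauchy's estimate $n$ times, and losing $1/n$ of the radius each time, we get
\[
|f_n(0)|\le(n+H)^nM(f,1)\le n!\,e^{n+H}M(f,1).
\]
Along any ray $z=se^{i\vartheta}$, the equation $f_n'=h_{n+1}f_n+f_{n+1}$ shows that the functions $\phi_n(s):=e^{-Hs}|f_n(z)|$ satisfy $\phi_n(s)\le|f_n(0)|+\int_0^s\phi_{n+1}$. Therefore
\[
M(f,R)\le e^{HR}\sum_{n<\mu}|f_n(0)|\frac{R^n}{n!}\le e^\mu\sum_{n<\mu}(eR)^nM(f,1)\le(e^2R)^\mu M(f,1).
\]
The bound on the zeros follows from Lemma~\ref{lem:factor} and the choice of $R$.
\end{proof}

\subsection{Clusters}

\begin{defi}[Clusters]
A \emph{cluster} $\cY$ consists of a center $a\in\Delta(1)$, a radius $0<r\le1/60$, a nonempty finite set $Y\subset\Delta(a,r)$ and a multiplicity $S\ge1$. Its \emph{length} is $S\cdot\#Y$, and its \emph{functionals} are the maps $f\mapsto r^sf^{(s)}(y)/s!$ for $y\in Y$ and $0\le s<S$. We put
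\[
\|f\|_\cY:=\max_{y\in Y}\sum_{s<S}\frac{r^s|f^{(s)}(y)|}{s!},\qquad\Phi_\cY(j):=-\log\min_p\|p\|_\cY,
\]
where $p$ runs over the monic polynomials of degree $j$ with all zeros in $\Delta(a,1/10)$. We call $\Phi_\cY$ the \emph{Chebyshev function} of $\cY$, and we call a minimizer $p$ \emph{extremal}.
\end{defi}

The seminorm $\|\cdot\|_\cY$ is submultiplicative, and by Cauchy's estimates $\|f\|_\cY\le2\max_{\Delta(a,3r)}|f|$. The value $\Phi_\cY(j)$ is finite when $j$ is smaller than the length. Since $\|z-a\|_\cY\le2r$, submultiplicativity gives
\begin{equation}\label{eq:super}
\Phi_\cY(i+j)\ge\Phi_\cY(i)+\Phi_\cY(j),\qquad\Phi_\cY(j)\ge j\log\frac1{2r}\ge j.
\end{equation}
In particular $\Phi_\cY$ is nondecreasing, and $\Phi_\cY(qj)\ge q\Phi_\cY(j)$ for positive integers $q$. The maximum of two Chebyshev functions also has these two properties.

\begin{lem}\label{lem:cluster}
Let $\cY$ be a cluster with center $a$.
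\begin{enumerate}
\item If $f$ is holomorphic on $\Delta(\varrho)$, where $\varrho\ge3$, and is divisible by an extremal polynomial of degree $j$, then $\|f\|_\cY\le2(\varrho-2)^{-j}e^{-\Phi_\cY(j)}M(f,\varrho)$.
\item If $f\ne0$ lies in a moderate space of dimension $\mu$ and has at most $\nu$ zeros in $\Delta(a,1/10)$, then $\|f\|_\cY\ge e^{-\Phi_\cY(\nu)-C\mu}M(f,3)$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), let $p$ be the extremal polynomial. Then $\|f\|_\cY\le2\|p\|_\cY M(f/p,\varrho)$, and $|p|\ge(\varrho-2)^j$ on $|z|=\varrho$.

For (2), write $f=p_av$, where $p_a$ is the monic polynomial formed from the zeros in $\Delta(a,1/10)$. The other zeros of $f$ are at distance at least $1/20$ from $\Delta(a,3r)$. Lemmas~\ref{lem:factor} and~\ref{lem:growth} therefore give $|v|\ge e^{-C\mu}M(f,3)$ on that disc. Now use
\[
e^{-\Phi_\cY(\nu)}\le\|p_a\|_\cY\le\|f\|_\cY\,\|1/v\|_\cY.\qedhere
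\]
\end{proof}

\subsection{Elements of controlled magnitude}
The following is our main construction.

\begin{prop}\label{prop:two}
There is an absolute constant $r_0\le1/60$, the reciprocal of an integer, with the following property. Let $t\ge1$ be an integer. Let $\cY_1,\cY_2$ be clusters of radius $r_0$, multiplicity at most $2^t$ and length greater than $6t$, whose centers are at distance greater than $1/5$. Put $\Phi:=\max(\Phi_{\cY_1},\Phi_{\cY_2})$.

Let $E$ be a moderate space with a basis $f_1,\dots,f_{5t}$, and let $N\ge\log(5t)$. Suppose that for each functional $\phi$ of either cluster, the vector $(\phi(f_i))_i$ lies in $K^{5t}$ and has size at most $N$. Then there is $\xi\in K^*$ of size $O(N)$ with
\[
\Phi(t)\le\log|\xi|\le2\Phi(6t).
\]
\end{prop}
\begin{proof}
By symmetry we may assume that $\Phi(4t)=\Phi_{\cY_1}(4t)$. Let $U$ and $V$ be the sets of functionals of $\cY_1$ and $\cY_2$. The seminorms $|\cdot|_U$ and $|\cdot|_V$ agree with $\|\cdot\|_{\cY_1}$ and $\|\cdot\|_{\cY_2}$ up to a factor $2^t$.

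A nonzero $f\in E$ has at most $6t$ zeros in $\Delta(4)$. By Lemma~\ref{lem:cluster}(2), both seminorms are therefore norms on $E$, and
\[
|f|_U\ge e^{-\Phi(6t)-Ct}M(f,3)\ge e^{-\Phi(6t)-Ct}|f|_V.
\]

Let $E'\subset E$ be the subspace of functions divisible by a fixed extremal polynomial of degree $4t$ for $\cY_1$. Its codimension is at most $4t$. A nonzero $f\in E'$ has at least $4t$ zeros within $1/10$ of the center of $\cY_1$, and hence at most $2t$ zeros within $1/10$ of the center of $\cY_2$. Since $\Phi(2t)\le\Phi(4t)/2$, Lemma~\ref{lem:cluster} gives
\[
|f|_U\le2e^{-\Phi(4t)}M(f,3),\qquad|f|_V\ge e^{-\Phi(4t)/2-Ct}M(f,3).
\]
Proposition~\ref{prop:norms} now yields $\xi$ of size $O(N)$ with
\[
\tfrac12\Phi(4t)-Ct\le\log|\xi|\le\Phi(6t)+Ct.
\]
Here $C$ does not depend on the radius of the clusters, so we may choose $r_0$ with $\log(1/(2r_0))\ge C$. Then $Ct\le\Phi(t)$ by \eqref{eq:super}, and $\Phi(4t)\ge4\Phi(t)$ finishes the proof.
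\end{proof}

For exponentials we also need a variant that compares the values of a function with its coefficients. It gains a factor $\log t$, and is used only to obtain the integer parts in Theorem~\ref{thm:exp}.

\begin{prop}\label{prop:kernel}
Let $t\ge1$ be an integer, and let $1\le A\le t/R$ and $N\ge\log(5t)$. Let $\cX,\cY$ be clusters of center $0$, radius $r_0$ and length greater than $6t$. Suppose that $\cX$ has multiplicity $1$ and underlying set $X$, and that $\cY$ has multiplicity at most $2^t$. Suppose also that for each functional $\phi$ of $\cY$, the vector $(\phi(e^{A\eta z}))_{\eta\in X}$ has coordinates in $K$ and size at most $N$. Then there is $\xi\in K^*$ of size $O(N)$ with
\[
\Phi_\cX(t)+\Phi_\cY(t)+t\log(t/A)-Ct\le\log|\xi|\le\Phi_\cX(6t)+\Phi_\cY(6t)+Ct\log(2t).
\]
\end{prop}
\begin{proof}
Choose $X'\subset X$ with $5t$ elements and with Vandermonde determinant of maximal modulus. The space $E$ of functions $f=\sum_{\eta\in X'}c_\eta e^{A\eta z}$ is moderate. Let $U$ be the set of functionals of $\cY$, and let $V$ be the set of coordinates $c_\eta$. We verify the hypotheses of Proposition~\ref{prop:norms}.

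For (b), let $\Lambda_\eta$ be the Lagrange polynomials of $X'$. By the choice of $X'$, we have $|\Lambda_\eta|\le1$ on $X$. So the leading coefficient of $\Lambda_\eta$ has modulus at most $e^{\Phi_\cX(6t)}$, and the moduli of all its coefficients sum to at most $2^{5t}e^{\Phi_\cX(6t)}$. Since $c_\eta=(\Lambda_\eta(A^{-1}\partial)f)(0)$, Cauchy's estimates give
\[
|f|_V\le2^{5t}(5t)!\,e^{\Phi_\cX(6t)}M(f,3).
\]
Together with Lemma~\ref{lem:cluster}(2), applied to $\cY$ with $\nu=6t$, this proves (b) with the stated upper bound.

For (a), first impose the $2t$ conditions $\sum c_\eta\eta^n=0$ for $0\le n<2t$. Let $p$ be extremal of degree $2t$ for $\cX$, and put $\varrho:=t/A\ge20$. For fixed $z\in\Delta(\varrho)$, Hermite's interpolation formula writes $e^{Az\eta}$ as a polynomial in $\eta$ of degree less than $2t$, plus the remainder
\[
\frac{p(\eta)}{2\pi i}\oint_{|\zeta|=3}\frac{e^{Az\zeta}\,d\zeta}{p(\zeta)(\zeta-\eta)}.
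\]
On $X$ this remainder has modulus at most $2e^{3t-\Phi_\cX(2t)}$. Hence $M(f,\varrho)\le e^{Ct-\Phi_\cX(2t)}|f|_V$. Next impose $2t$ further conditions, making $f$ divisible by an extremal polynomial of degree $2t$ for $\cY$. As $(\varrho-2)^2\ge\varrho$, Lemma~\ref{lem:cluster}(1) gives
\[
|f|_U\le\varrho^{-t}e^{Ct-\Phi_\cX(2t)-\Phi_\cY(2t)}|f|_V
\]
on a subspace of codimension at most $4t$. This proves (a) with the stated lower bound.
\end{proof}

\section{Curves in presharp structures}\label{sec:wronsk}

Fix a presharp structure and a curve $\gamma$ as in Theorem~\ref{thm:count}. Covering $\Delta(1)$ by an absolute number of discs of radius $1/100$ and rescaling, we may assume that $\gamma$ is holomorphic on $\Delta(100)$ and that Fact~\ref{fact} holds for all circles in $\Delta(100)$. By analytic continuation, this does not change the Zariski closure of $\Gamma$. Our aim is to place ourselves in the setting of Proposition~\ref{prop:two}.

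\begin{lem}\label{lem:poly}
There is an integer $p=\poly_\cF(D,b)$ with the following property. Every function $f=P\circ\gamma\not\equiv0$ with $\deg P\le b$ can be written on $\Delta(50)$ as $f=qe^h$, where $q$ is a polynomial of degree at most $p$ and $h$ is holomorphic with $|h|\le p$. Consequently
\begin{equation}\label{eq:doubling}
M(f,50)\le(50/\rho)^{2p}M(f,\rho)\qquad\text{for }0<\rho\le1.
\end{equation}
\end{lem}
\begin{proof}
Choose $\varrho\in[99,100]$ such that $f$ has no zeros on $|z|=\varrho$. By Fact~\ref{fact}, a continuous branch of $\arg f(\varrho e^{is})$, $0\le s\le2\pi$, takes at most $\poly_\cF(D,b)$ values in $\pi/2+\pi\Z$. Its oscillation is therefore at most $\poly_\cF(D,b)$. By the argument principle, so is the number of zeros of $f$ in $\Delta(\varrho)$.

Write $f=qe^h$ on $\Delta(\varrho)$, where $q$ is a polynomial with exactly these zeros and $h(0)=0$. Then $\im h=\arg f-\arg q$ has oscillation at most $\poly_\cF(D,b)$ on the circle. The Borel--Carath\'eodory inequality bounds $|h|$ on $\Delta(50)$. Finally, \eqref{eq:doubling} follows from $M(q,50)\le(50/\rho)^pM(q,\rho)$.
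\end{proof}

\subsection{Wronskians}
A Wronskian of many functions need not have bounded format, so the axioms do not apply to it directly. We control it through \eqref{eq:doubling}.

\begin{lem}\label{lem:wronsk}
Let $E$ be a $\mu$-dimensional space of holomorphic functions on $\Delta(50)$, all of which satisfy \eqref{eq:doubling}. Then the Wronskian $W$ of any basis of $E$ satisfies $M(W,20)\le e^{\poly(p,\mu)}M(W,1)$.
\end{lem}
\begin{proof}
The claim does not depend on the basis. For a set $I$ of $\mu$ nonnegative integers, put $s(I):=\sum_{n\in I}n$. Let $v(I)$ be the modulus of the determinant formed by the Taylor coefficients at $0$, of orders in $I$, of a fixed basis. For each $0<\rho\le1$ some $I$ maximizes $v(I)\rho^{s(I)}$. For such an $I$, Cramer's rule provides a basis
\begin{equation}\label{eq:basis}
f_n=z^n+\sum_{m\notin I}c_{nm}z^m\quad(n\in I),\qquad|c_{nm}|\rho^m\le\rho^n,
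\end{equation}
which depends only on $I$. We have $M(f_n,\rho/2)\le2\rho^n$, so \eqref{eq:doubling} gives
\begin{equation}\label{eq:fn}
50^n\le M(f_n,50)\le2(100/\rho)^{2p}\rho^n.
\end{equation}
It follows that $n\le4p+1$, and so $s(I)\le s_0:=\mu(4p+1)$.

Let $Q\ge4$ be a number to be chosen. Among the radii $Q^{-2i}$ with $0\le i\le s_0+1$, there are two, $\rho'>\rho''$, whose maximizers have the same value of $s$. These maximizers then have the same value of $v$, so a single $I$ is a maximizer for both radii. Put $\rho:=\rho'/Q$. Using \eqref{eq:basis} at $\rho'$ for $m>n$ and at $\rho''$ for $m<n$, we obtain $|c_{nm}|\rho^{m-n}\le Q^{-|m-n|}$. Hence, for $n\in I$ and $0\le j<\mu$,
\[
\big|\rho^{j-n}f_n^{(j)}(\rho)-n(n-1)\cdots(n-j+1)\big|\le\sum_{m\ne n}(m+1)^\mu Q^{-|m-n|}\le\frac{e^{\poly(p,\mu)}}Q.
\]
The matrix $\big(n(n-1)\cdots(n-j+1)\big)_{n,j}$ has entries at most $e^{\poly(p,\mu)}$, and its determinant is a nonzero integer, being a Vandermonde determinant. So for a suitable $Q=e^{\poly(p,\mu)}$, the Wronskian of the $f_n$ satisfies
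\[
|W(\rho)|\ge\tfrac12\rho^{s(I)-\binom\mu2}\ge e^{-\poly(p,\mu)}.
\]
On the other hand, \eqref{eq:fn} at $\rho'$ and Cauchy's estimates give $M(W,20)\le e^{\poly(p,\mu)}$.
\end{proof}

\begin{prop}\label{prop:discs}
Let $f_1,\dots,f_\mu$ be linearly independent functions of the form $P\circ\gamma$ with $\deg P\le b$. There are a finite set $\Sigma\subset\Delta(4)$ containing $0$ and a number $\Theta\ge1$, with $\#\Sigma$ and $\Theta$ at most $\poly_\cF(D,b,\mu)$, such that the following holds. If $a\in\Delta(1)$ and $0<\rho\le\dist(a,\Sigma)/\Theta$, then for every $1\le i\le\mu$ the span of $f_1(a+\rho z),\dots,f_i(a+\rho z)$ is moderate.
\end{prop}
\begin{proof}
Let $W_i$ be the Wronskian of $f_1,\dots,f_i$, and put $W_0:=1$. Let $\Sigma$ consist of $0$ and the zeros of all the $W_i$ in $\Delta(4)$. Lemmas~\ref{lem:wronsk} and~\ref{lem:factor} bound $\#\Sigma$, and show that
\[
|W_i'/W_i|\le\frac{\poly_\cF(D,b,\mu)}{\dist(z,\Sigma)}\qquad\text{on }\Delta(2)\setminus\Sigma.
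\]
Put $h_i:=W_i'/W_i-W_{i-1}'/W_{i-1}$. By induction on $i$, the operator $(\partial-h_i)\cdots(\partial-h_1)$ is $f\mapsto W(f_1,\dots,f_i,f)/W_i$, so it annihilates $f_1,\dots,f_i$. Rescaling replaces $h_i$ by $\rho h_i(a+\rho z)$. For a suitable $\Theta=\poly_\cF(D,b,\mu)$, this is bounded by $1/(R+1)$ on $\Delta(R)$.
\end{proof}

\subsection{Finding two clusters}

\begin{prop}\label{prop:find}
Suppose that the coordinate $\gamma_1$ is nonconstant, and let $\Sigma,\Theta$ be as above. Let $T\ge1$, and let $Z\subset\Delta(1)$ be a finite set such that $\gamma_1(z)$ lies in $K$ and has size at most $T$ for each $z\in Z$. Let $\nu\ge2$ be an integer. If
\[
\#Z\ge C\cdot\poly_\cF(D,T,\#\Sigma,\Theta,\nu),
\]
then there are $a,a'\in Z$ and $0<\rho\le\dist(a,\Sigma)/\Theta$ such that $\rho/2\le|a-a'|<\rho$, and each of $\Delta(a,r_0\rho)$ and $\Delta(a',r_0\rho)$ contains at least $\nu$ points of $Z$.
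\end{prop}
\begin{proof}
By an \emph{annulus about $\sigma$} we mean a set $\{2^i\le|z-\sigma|<2^{i+1}\}$ with $i\in\Z$.

\textbf{Step 1}: We show that for every $\sigma\in\Delta(4)$, at most $m:=C\poly_\cF(D,T)$ annuli about $\sigma$ meet $Z$. Write $f:=\gamma_1-\gamma_1(\sigma)=qe^h$ as in Lemma~\ref{lem:poly}, with $b=1$. Discard the annuli that contain a zero of $q$, together with their neighbors; there are at most $3p$ of these. On the remaining annuli, each zero $\zeta$ of $q$ satisfies
\[
\tfrac12\le\frac{|z-\zeta|}{\max(|z-\sigma|,|\zeta-\sigma|)}\le\tfrac32.
\]
One of these zeros is $\sigma$. So for $z,z'$ in the remaining annuli with $|z'-\sigma|\le|z-\sigma|$, we have
\[
\frac{|f(z')|}{|f(z)|}\le(3e^2)^p\,\frac{|z'-\sigma|}{|z-\sigma|}.
\]
If $m_1$ annuli meet $Z$, we can therefore choose $m_2\ge(m_1-3p)/(Cp)$ points $z_i\in Z$ with $0<|f(z_{i+1})|\le|f(z_i)|/100$. The numbers $\log|\gamma_1(z_i)-\gamma_1(z_{i+1})|$ are then more than $4$ apart. They lie in the difference set $\cL_{2T+1}-\cL_{2T+1}$, so Lemma~\ref{lem:mag} gives $m_2=O(T^{2k+2})$. Since $k+2\le n\le\cF$, the claim follows.

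\textbf{Step 2}: Sort the points of $Z\setminus\Sigma$ according to a nearest point $\sigma\in\Sigma$ and to the annulus about $\sigma$ that contains them. Then cut each annulus into $O(\Theta^2)$ small pieces. We obtain $Z_0\subset Z\setminus\Sigma$ with
\[
\#Z_0\ge\frac{\#Z-\#\Sigma}{Cm\Theta^2\,\#\Sigma},\qquad\diam Z_0\le\frac{\dist(z,\Sigma)}{2\Theta}\quad\text{for all }z\in Z_0.
\]
By the hypothesis on $\#Z$, we may assume that $\#Z_0\ge C'm\nu$ for a large absolute constant $C'$.

\textbf{Step 3}: Let $\Delta(a,\rho_*)$ have the smallest radius among the discs that are centered in $Z_0$ and contain at least $\nu$ points of $Z_0$. Then $\rho_*>0$, and a set of diameter less than $\rho_*$ contains fewer than $\nu$ points of $Z_0$. Hence $\Delta(a,\rho_*/r_0)$ contains only $O(\nu)$ points of $Z_0$. By Step 1, some annulus $\{\rho/2\le|z-a|<\rho\}$ contains at least $C'\nu/2$ of the other points of $Z_0$. For this annulus we have $\rho_*\le r_0\rho$ and $\rho\le2\diam Z_0$. Cut it into an absolute number of pieces of diameter at most $r_0\rho$. One piece contains at least $\nu$ points of $Z_0$, and we let $a'$ be one of them.
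\end{proof}

\section{Proof of the main results}\label{sec:main}

\subsection{Proof of Theorem~\ref{thm:count}}
We keep the normalization of Section~\ref{sec:wronsk}. After reordering, the coordinates $\gamma_1,\dots,\gamma_{k+2}$ are algebraically independent over $\C$. Let $b\ge2$ be an integer to be chosen, and let $f_1,\dots,f_\mu$ be the monomials of degree at most $b$ in these coordinates, so that $\mu=\binom{b+k+2}{k+2}$. Let $\Sigma,\Theta$ be given by Proposition~\ref{prop:discs}.

Let $Z\subset\Delta(1)$ contain one preimage of each point of the finite set $\Gamma(K,T)$. For $z\in Z$, the vector $(f_i(z))_i$ has size at most $bT$. Put $N:=(k+2)bT$, so that $N\ge\log\mu$.

Suppose that $\#Z$ is large enough for Proposition~\ref{prop:find} to apply with $\nu=2\mu$. In the coordinate $(z-a)/\rho$, we obtain two clusters of radius $r_0$, multiplicity $1$ and length at least $2\mu$, whose centers are at distance at least $1/2$. In this coordinate the span of $f_1,\dots,f_{5t}$ is moderate whenever $5t\le\mu$. Let $\Phi$ be the maximum of the two Chebyshev functions, and let $I$ be the largest integer with $5\cdot6^I\le\mu$. For $1\le i\le I$, Proposition~\ref{prop:two} gives $\xi_i\in K^*$ of size $O(N)$ with
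\[
\Phi(6^i)\le\log|\xi_i|\le2\Phi(6^{i+1}).
\]
Put $\xi_0:=2$. For $j>i$ we have $\Phi(6^j)\ge6^{j-i-1}\Phi(6^{i+1})$ and $\Phi(6^j)\ge6^j$. So $\xi_0,\dots,\xi_I$ is a $12$-ladder, and \eqref{eq:crit1} gives
\[
b^{k+2}\le C(bT\log b)^{k+1}.
\]
This is false for $b=\lceil C_1T^{k+2}\rceil$, if $C_1$ is large enough in terms of $K$ and $u$. For this $b$, the hypothesis of Proposition~\ref{prop:find} on $\#Z$ must therefore fail. That is,
\[
\#Z\le C\poly_\cF(D,T,b,\mu)\le C\poly_\cF(D,T).
\]
\qed

\subsection{Proof of Theorem~\ref{thm:exp}}
We treat the three cases together. Let $K$ be the field in question, with the listed numbers as generators, and let $k$ be its transcendence degree. Let $N$ be a large integer. Constants may now depend on the $x_i$ and the $y_j$, but not on $N$.

\medskip\noindent\textbf{Step 1}: \emph{Parameters.} Put $S:=\lfloor N/\log N\rfloor$, and let $(S_1,S_2)$ be $(1,1)$, $(1,S)$ or $(S,S)$ in cases (1), (2) and (3) respectively. Define $J$ by $(J/S_1)^{1/d}(J/S_2)^{1/\ell}=N$, and put
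\[
L:=\lceil(J/S_1)^{1/d}\rceil,\qquad H:=\lceil(J/S_2)^{1/\ell}\rceil.
\]
Up to bounded factors, $J$ is given by the following table, which also defines $\tau$.
\[
\begin{array}{c|c|c}
\text{case}&\tau&J\\\hline
(1)&d\ell/(d+\ell)&N^\tau\\
(2)&(d\ell+d)/(d+\ell)&N^\tau(\log N)^{-d/(d+\ell)}\\
(3)&1+d\ell/(d+\ell)&N^\tau(\log N)^{-1}
\end{array}
\]
We must show that $k+1>\tau$ in cases (1) and (2), and that $k+1\ge\tau$ in case (3). The hypotheses say that $\tau>1$. It follows that for some $\eps>0$ and all large $N$,
\[
J\ge N^{1+\eps},\qquad N^\eps\le L\le N^{1-\eps},\qquad H\ge N^\eps,\qquad N\le LH\le4N.
\]

Fix an integer $q\ge r_0^{-1}\max(\sum|x_i|,\sum|y_j|)$. Let $\cX$ and $\cY$ be the clusters of center $0$ and radius $r_0$, with multiplicities $S_1$ and $S_2$, on the sets
\[
\Big\{\frac{g\cdot x}{qL}:g\in\{0,\dots,L-1\}^d\Big\}\qquad\text{and}\qquad\Big\{\frac{h\cdot y}{qH}:h\in\{0,\dots,H-1\}^\ell\Big\}.
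\]
By linear independence, both have length at least $J$. Let $\cX'$ be the translate of $\cX$ by $mx_1/(qL)$, where $m:=\lfloor qL/|x_1|\rfloor$. Its center has modulus between $1/2$ and $1$, and $\Phi_{\cX'}=\Phi_\cX$.

Put $t_0:=\lceil N/\log N\rceil$ and $t_i:=6^it_0$, and let $I$ be the largest integer with $6t_I<J$. Then $t_I\ge J/36$, and $I$ has the order of $\log N$. Put $\xi_0:=2^{t_0}$, which has size at most $t_0$.

\medskip\noindent\textbf{Step 2}: \emph{The lower part of the ladder.} Let $1\le i\le I$ and $t=t_i$. Put
\[
\vartheta_i:=(5t/J)^{1/(\ell+1)}\le6^{-(I-i)/(\ell+1)},\qquad H':=\lceil\vartheta_iH\rceil,\qquad S':=\lceil\vartheta_iS_2\rceil.
\]
Since $S'H'^\ell\ge5t$, we can choose $5t$ pairs $(h,s)$ with $h\in\{0,\dots,H'-1\}^\ell$ and $0\le s<S'$, forming a set that is closed under decreasing $s$. Let $E$ be spanned by the corresponding functions of $z$,
\[
w^se^{(h\cdot y)w},\qquad\text{where }w=qLz.
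\]
They are linearly independent, because the numbers $h\cdot y$ are distinct. They are annihilated by the product of the operators $\partial-qL(h\cdot y)$, one for each chosen pair. The constants $qL(h\cdot y)$ are $O(N_i)$, where
\[
N_i:=\vartheta_iN+N^{1-\eps}.
\]
The ratio $N_i/t_i$ decreases with $i$, and it is at most $(5t_0/J)^{1/(\ell+1)}\log N+N^{-\eps}\log N$, which tends to $0$. So $E$ is moderate for large $N$.

At the points of $\cX$ and $\cX'$ we have $w=g\cdot x$ with nonnegative integers $g_1,\dots,g_d=O(L)$. There the basis functions take the values
\[
(g\cdot x)^s\prod_{\alpha,\beta}(e^{x_\alpha y_\beta})^{g_\alpha h_\beta}.
\]
In case (1) we have $s=0$, and in case (2) the $x_\alpha$ are among the generators. In both cases $S_1=1$, and these values lie in $\cA_{O(LH'+S'\log N)}\subset\cA_{O(N_i)}$. In case (3) the functionals also involve derivatives of order $s'<S$. These introduce the factor $(r_0qL)^{s'}/s'!$ and polynomials of degree less than $2S$ in the $x_\alpha$ and $y_\beta$, with integer coefficients bounded by $e^{O(S\log N)}$. So in case (3) each coefficient vector has size $O(N)$.

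Proposition~\ref{prop:two}, applied to $\cX$ and $\cX'$, now gives $\xi_i\in K^*$ with
\begin{equation}\label{eq:low}
\Phi_\cX(t_i)\le\log|\xi_i|\le2\Phi_\cX(t_{i+1}).
\end{equation}
Its size is $O(N_i)$ in cases (1) and (2), and $O(N)$ in case (3). By \eqref{eq:super}, the sequence $\xi_0,\dots,\xi_I$ is a $12$-ladder. Thus \eqref{eq:crit1} gives $J\le C(N\log N)^{k+1}$, and letting $N\to\infty$ we get $k+1\ge\tau$. This proves case (3).

\medskip\noindent\textbf{Step 3}: \emph{The top of the ladder.} From now on we are in case (1) or (2), so $\cX$ has multiplicity $1$. Put
\[
I_1:=I-\lceil(\ell+1)\log\log N\rceil,\qquad\Psi(t):=\Phi_\cX(t)+\Phi_\cY(t)+t\log N.
\]
For $I_1\le i\le I$, we replace $\xi_i$ by the element that Proposition~\ref{prop:kernel} provides for $t=t_i$ and $A=q^2LH$.

Let us check the hypotheses. We have $A=O(N)$, and $t_i\ge N^{1+\eps/2}$ for large $N$. For $\eta=g\cdot x/(qL)$, the functional of order $s$ at the point $h\cdot y/(qH)$ of $\cY$ takes the following value on $e^{A\eta z}$:
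\[
\frac{r_0^s}{s!}\,(qH\,g\cdot x)^s\prod_{\alpha,\beta}(e^{x_\alpha y_\beta})^{g_\alpha h_\beta}.
\]
Here $s<S_2$, so the coefficient vectors have size $O(N)$. Both $\log(t_i/A)$ and $\log t_i$ have the order of $\log N$. Hence the new $\xi_i$ has size $O(N)$ and satisfies
\begin{equation}\label{eq:top}
c\Psi(t_i)\le\log|\xi_i|\le C\Psi(t_{i+1}).
\end{equation}
The function $\Psi$ is superadditive and $\Psi\ge\Phi_\cX$. So by \eqref{eq:low} and \eqref{eq:top}, the modified sequence is a $B$-ladder with $B$ independent of $N$.

\medskip\noindent\textbf{Step 4}: \emph{Conclusion.} We apply \eqref{eq:crit2} with $\kappa=\log N$. By \eqref{eq:top} we have $\log|\xi_{I_1}|\ge ct_{I_1}\log N$, so the left side is at least $ct_I\log N\ge cJ\log N$. The sizes of the $\xi_i$ with $i<I_1$ add up to at most
\[
t_0+C\sum_{1\le i<I_1}\big(6^{-(I-i)/(\ell+1)}N+N^{1-\eps}\big)=O(N/\log N).
\]
The remaining sizes add up to $O(N\log\log N)$. Therefore
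\[
J\log N\le C(N\log\log N)^{k+1}.
\]
In both cases $J\log N\ge cN^\tau(\log N)^{\ell/(d+\ell)}$. Letting $N\to\infty$, we conclude that $k+1>\tau$, that is, $k\ge\lfloor\tau\rfloor$. \qed

\section{Elliptic functions}\label{sec:ell}

Theorem~\ref{thm:count} gives a transcendence statement whenever a definable curve carries a large group of points. We illustrate this with a Weierstrass function $\wp$, whose invariants $g_2,g_3$ may be arbitrary complex numbers. Its field of multiplications is the field of fractions of the endomorphism ring of its lattice. We use three known results.
\begin{enumerate}
\item[(i)] The structure $\R_{\mathrm{rPfaff}}$ generated by the restricted Pfaffian functions is \so-minimal \cite{BV,BNZ}. It defines $\wp$ near a suitable regular point, since the real and imaginary parts of a local inverse are Pfaffian \cite{Mac}. By the addition formula, it then defines $1/\wp$ near $0$.
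\item[(ii)] If $x_1,\dots,x_d$ are linearly independent over the field of multiplications, then $\wp(x_1z),\dots,\wp(x_dz)$ are algebraically independent over $\C$ \cite{BK}.
\item[(iii)] The Weierstrass cubic has a complete system of addition laws of bidegree $(2,2)$ with coefficients in $\Z[g_2,g_3]$ \cite{BL}.
\end{enumerate}

\begin{thm}
For every $\wp$ and $d$ there is $\ell_0$ with the following property. Let $x_1,\dots,x_d$ be linearly independent over the field of multiplications, and let $y_1,\dots,y_\ell$ be linearly independent over $\Q$, where $\ell\ge\ell_0$. Then $g_2$, $g_3$ and the finite values among the $\wp(x_iy_j)$ generate a field of transcendence degree at least $d-1$.
\end{thm}
\begin{proof}
Adjoin the finite values $\wp'(x_iy_j)$, which does not change the transcendence degree, and call the resulting field $K$. Suppose that its transcendence degree is at most $d-2$. For small $\delta>0$, consider
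\[
\gamma(z):=\big(1/\wp(\delta x_1z),\dots,1/\wp(\delta x_dz)\big).
\]
It is holomorphic on $\Delta(2)$, and at most two-to-one there. By (i), its format is bounded in terms of $\wp$ and $d$. By (ii), its image is Zariski dense in $\C^d$. So Theorem~\ref{thm:count} gives $\#\Gamma(K,T)=O(T^\kappa)$, where $\kappa$ depends only on $\wp$ and $d$.

By the pigeonhole principle, for large $H$ there are at least $cH^{\ell-2}$ nonzero $h\in\Z^\ell$ with $\max|h_j|\le H$ and $|h\cdot y|\le\delta$. The point of the cubic with parameter $x_i(h\cdot y)$ can be computed in $\log_2H+O(1)$ steps. Each step is a doubling followed by the addition of one of finitely many fixed points. By (iii), it takes homogeneous coordinates in $\cA_N$ to homogeneous coordinates in $\cA_{8N+C}$. Hence $\gamma(h\cdot y/\delta)$ lies in $K^d$ and has size $O(H^3)$. It follows that $H^{\ell-2}=O(H^{3\kappa})$, so $\ell\le3\kappa+2$.
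\end{proof}

\end{document}
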